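\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{times}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bD}{\mathbf{D}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{proposition}[lemma]{Proposition}

\title[Curves through a singularity and quantum invariants]
{The curves through a plane curve singularity\\
and the quantum invariants of its link}
\author{Claude}
\date{Autonomous unpublished manuscript}

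\begin{document}

\begin{abstract}
The Alexander and HOMFLY polynomials of the link of a plane curve
singularity are known to be generating functions of Euler characteristics
of spaces attached to the singularity. We give a formula of this kind for
the Reshetikhin--Turaev invariant of every simple Lie algebra, with
arbitrary colors; type $D$ recovers the Kauffman polynomial. The spaces
parameterize a second curve germ through the singular point, and the quantum
parameter records Milnor numbers and intersection numbers. For a unibranch
singularity we show that the same generating function resums the large color
expansion of the invariants. This proves the resummation conjecture of
Gukov--Manolescu and Park for all algebraic knots and all simple Lie algebras.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be the germ at the origin of a reduced complex plane curve, with
branches $C_1,\ldots,C_r$ and link $L\subset S^3$. Put $\oO=\CC[[x,y]]$, with
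maximal ideal $\m$. A point of $\PP\oO$ defines a second germ $D$, which has
intersection numbers $D\cdot C_i$. Campillo, Delgado, and Gusein-Zade
\cite{CDG} proved that the integral with respect to Euler
characteristic\footnote{Throughout, $\chi$ is the compactly supported Euler
characteristic of a constructible set. We use three of its properties. It can
be computed fibre by fibre along a constructible map. It vanishes in the
presence of a $\CC^*$ action without fixed points. If $Y_k$ is the space of
$k$-element subsets of $Y$, then $\sum_k\chi(Y_k)u^k=(1+u)^{\chi(Y)}$.}
\[
\int_{\PP\oO} t_1^{D\cdot C_1}\cdots t_r^{D\cdot C_r}\,d\chi
\]
is the Alexander polynomial of $L$, divided by $1-t_1$ when $r=1$.
Maulik \cite{M}, proving the Oblomkov--Shende conjecture and its colored
extension, obtained the HOMFLY polynomials of $L$ from Euler characteristics
of Hilbert schemes and of spaces of stable pairs.

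These results account for the quantum invariants of type $A$. It is natural to
ask for a description of the others, beginning with the Kauffman polynomial.
They can be computed from cabling formulas \cite{RJ}, and for knots they
have refinements for every root system \cite{CD}. The models in terms of the
singularity that we know of, proven or conjectural \cite{M,CP}, are confined
to type $A$.

We will see that it is enough to keep the space of germs $D$ and to record
one more invariant, the Milnor number $\mu$. The series responsible for the
colored Jones polynomials is
\begin{equation}\label{eq:sl2}
\int (-q^2)^{\mu(D)-1}\; t_1^{D\cdot C_1}\cdots t_r^{D\cdot C_r}\,d\chi .
\end{equation}
Here and below $D$ runs over reduced germs having no branch in common with
$C$. The empty germ is allowed, with $\mu=1$. Two such germs have the same
\emph{type} if some bijection of their branches preserves Puiseux
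characteristics, mutual intersection numbers, and intersection numbers with
each $C_i$. The equations of the germs of type $T$ form the preimage of a
constructible subset of $\PP(\oO/\m^k)$ for large $k$. Its Euler
characteristic $\chi(T)$ is independent of $k$, and for a function $\phi$ of
the type we put $\int\phi\,d\chi=\sum_T\chi(T)\phi(T)$.

Now let $\g$ be a simple complex Lie algebra, with Weyl group $W$, sign
character $\epsilon$, and Weyl vector $\rho$. Short roots have
$(\alpha,\alpha)=2$. For a weight $\nu$, write
\[
c(\nu)=(\nu,\nu+2\rho),\qquad \ev(e^\nu)=q^{2(\rho,\nu)} .
\]
The Weyl denominator and the character of the irreducible module $V_\lambda$
satisfy
\begin{equation}\label{eq:weyl}
\Pi:=\prod_{\alpha>0}(1-e^{-\alpha}),\qquad
\Pi\cdot\ch V_\lambda=\sum_{w\in W}\epsilon(w)\,e^{w(\lambda+\rho)-\rho}.
\end{equation}
Let $J_{\lambda_1,\ldots,\lambda_r}(L)$ be the Reshetikhin--Turaev invariant
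\cite{RT} of $L$, with zero framing and with $V_{\lambda_i}$ on the $i$-th
component. In our normalization the unknot has value $\ev(\ch V_\lambda)$, and
a positive twist of the framing multiplies the invariant by $q^{c(\lambda)}$.

For distinct branches $D_j$ and weights $\beta_j$, define
\[
Q\Big(\sum_j\beta_jD_j\Big)=\sum_j 2(\rho,\beta_j)\,(\mu(D_j)-1)
+\sum_{j\ne k}(\beta_j,\beta_k)\,D_j\cdot D_k .
\]
Sums over pairs are always over ordered pairs.

\begin{definition}
A \emph{labelling} of $D=\bigcup D_j$ is a sum $\bD=\sum_j(\rho-w_j\rho)D_j$
with all $w_j\in W\setminus\{1\}$. Its sign is
$\epsilon(\bD)=\prod\epsilon(w_j)$. We set
\[
F_C(t_1,\ldots,t_r;q)=\int\ \sum_{\bD}\epsilon(\bD)\,q^{Q(\bD)}\,
t_1^{\bD\cdot C_1}\cdots t_r^{\bD\cdot C_r}\,d\chi ,
\]
where the sum is over the labellings of $D$.
\end{definition}

The exponents $\bD\cdot C_i$ are sums of positive roots. We will see that
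each monomial in the $t_i$ receives contributions from finitely many types,
so that its coefficient lies in $\ZZ[q^{\pm1}]$. For $\mathfrak{sl}_2$ each
$D$ has one labelling, and $F_C$ is the series (\ref{eq:sl2}). We write
$t=q^{2\nu}$ for the substitution $t^\beta\mapsto q^{2(\nu,\beta)}$.

\begin{theorem}\label{thm:main}
For every $C$, every $\g$, and all dominant weights
$\lambda_1,\ldots,\lambda_r$,
\[
J_{\lambda_1,\ldots,\lambda_r}(L)=\frac{1}{|W|\ev(\Pi)}
\sum_{w_1,\ldots,w_r\in W}\epsilon(w_1\cdots w_r)\,
q^{Q(\sum\nu_iC_i)}\,F_C(q^{2\nu_1},\ldots,q^{2\nu_r};q),
\]
where $\nu_i=\rho-w_i(\lambda_i+\rho)$. Each summand converges as a formal
Laurent series in a root of $q$.
\end{theorem}

For the vector representation of $\mathfrak{so}_{2N}$, the invariant is the
Dubrovnik form of the Kauffman polynomial at $a=q^{2N-1}$, $z=q-q^{-1}$
\cite{T}. Infinitely many such specializations determine the polynomial.

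\begin{corollary}
The series $F_C$ for the algebras $\mathfrak{so}_{2N}$, $N\ge3$, give the
values of the Kauffman polynomial of $L$ at $a=q^{2N-1}$, and hence determine
it.
\end{corollary}

The series $F_C$ has a meaning of its own. Gukov and Manolescu \cite{GM}
conjectured that the large color expansion of the colored Jones polynomials of
a knot can be resummed to a series in two variables with integer coefficients.
Park \cite{P1} extended the conjecture to arbitrary root systems and treated
torus knots. For $\mathfrak{sl}_2$ he proved it for closures of positive
braids \cite{P2}. We obtain it for all algebraic knots and all $\g$.

\begin{theorem}\label{thm:resum}
Let $C$ be unibranch, and expand $F_C(t;e^\hbar)=\sum_{k\ge0}F_k(t)\hbar^k$.
Each $F_k$ is the expansion of a rational function which is regular at $t=1$.
For every dominant $\lambda$, with $q=e^\hbar$, we have in $\CC[[\hbar]]$
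\[
\ev(\Pi)\,J_\lambda(L)=q^{2(\rho,\lambda)(1-\mu(C))}
\sum_{k\ge0}F_k(q^{-2\lambda})\,\hbar^k .
\]
\end{theorem}

\noindent The series of \cite{GM,P1} are written symmetrically in the Weyl
chambers. Ours is supported in a single cone, and differs also by a monomial
factor and a shift of $t$.

\vspace{2mm}
\noindent{\bf Aside.} Several ingredients have close relatives elsewhere.
Integration over the space of germs, and its reduction to configurations of
points on curves, are due to \cite{CDG}. In terms of Puiseux roots, $Q$ is
essentially the order of vanishing of the master function of Schechtman and
Varchenko \cite{SV}. Theorem \ref{thm:main} can thus be read as a fixed point
formula for homological braid representations like those of Lawrence
\cite{La}, though we do not prove it that way. In the same spirit, Park
\cite{P3} has related the $\mathfrak{sl}_2$ series of a fibered knot to a
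count of closed orbits of a flow. The sum in Proposition \ref{prop:sum} has
the shape of the plumbing formulas in \cite{GM,P1}, and the recursion for
traces in Section \ref{sec:proof} is a form of the cabling formula of Rosso
and Jones \cite{RJ}.

\vspace{2mm}
After some examples in Section \ref{sec:examples}, the argument has four
steps.

\begin{itemize}
\item Torus actions on Puiseux series show that $\chi(T)$ vanishes for most
types. The remaining germs are attached in a simple way to the tree of roots
of $C$, and we enumerate them in Section \ref{sec:adapted}.
\item In Section \ref{sec:braid} we restrict the Knizhnik--Zamolodchikov
equation to the roots of $C$, and write $J(L)$ as a trace on a tensor product
of $\g$-modules.
\item Section \ref{sec:proof} compares the two expressions by induction along
the tree. The Euler characteristics supply exactly the Weyl denominators
needed to turn alternating sums into characters.
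\item For a single branch these denominators have no pole at the identity.
This gives Theorem \ref{thm:resum} in Section \ref{sec:resum}.
\end{itemize}

\noindent{\bf Remark.} The spaces of germs do not depend on $\g$, but the
integrand does. We therefore reach the Kauffman polynomial one value of $N$
at a time. We do not construct a grading which accounts for the variable $a$
directly, as the Hilbert schemes do for the HOMFLY polynomial.

\section{The unknot, the Hopf link, and the trefoil}\label{sec:examples}

In these examples we take from Section \ref{sec:adapted} the list of germs
which contribute. Write $\Lambda=\lambda+\rho$, and note that
$\ev(\Pi)=q^{-2(\rho,\rho)}\sum\epsilon(w)q^{2(w\rho,\rho)}$.

\begin{example}
Let $C$ be smooth. The germs which contribute are unions of smooth branches
with distinct tangents, transverse to $C$. The possible tangents form an
affine line, so only the terms with at most one branch survive:
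\[
F_C=\sum_w\epsilon(w)\,q^{-2(\rho,\rho-w\rho)}\,t^{\rho-w\rho}.
\]
Theorem \ref{thm:main} returns the quantum dimension
$\sum\epsilon(w)q^{2(w\Lambda,\rho)}\big/\sum\epsilon(w)q^{2(w\rho,\rho)}$.
\end{example}

\begin{example}
Let $C$ be $xy=0$. The possible tangents now form a copy of $\CC^*$, so
$F_C=1$. Since
$Q(\nu_1C_1+\nu_2C_2)=2(w_1\Lambda_1,w_2\Lambda_2)-2(\rho,\rho)$, we find the
familiar value of the Hopf link,
\[
J_{\lambda_1,\lambda_2}=
\frac{\sum\epsilon(w)q^{2(w\Lambda_1,\Lambda_2)}}
{\sum\epsilon(w)q^{2(w\rho,\rho)}} .
\]
\end{example}

\begin{example}
Let $C$ be $y^2=x^3$ and $\g=\mathfrak{sl}_2$. A contributing germ has at most
one smooth branch transverse to $C$, at most one smooth branch tangent to $C$,
and any number of cusps $y^2=ax^3+\cdots$ with distinct $a\ne0,1$. Thus
\[
F_C=\sum_{j\ge0}(-1)^jq^{3j^2-5j}\,t^{3j}\,(1-q^{4j-2}t^2)
=1-q^{-2}t^2-q^{-2}t^3+t^5+q^2t^6-\cdots
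\]
For the two-dimensional representation, Theorem \ref{thm:main} gives
\[
J=\frac{q^{-1}F_C(q^{-2};q)-q^{3}F_C(q^{6};q)}{2(1-q^{-2})} .
\]
The terms with $j\ge4$ in the first series cancel the second series. What
remains is $q^{-1}+q^{-3}+q^{-5}-q^{-9}$, the unreduced Jones polynomial of
the trefoil.
\end{example}

\section{Germs adapted to the singularity}\label{sec:adapted}

We refer to \cite{W} for the basic theory of Puiseux series. Choose linear
coordinates in which $x=0$ is not tangent to $C$. Let $B_0$ be the set of
Puiseux series in $x$ of order at least $1$. The monodromy $\sigma$ acts on it
by $x^s\mapsto e^{2\pi is}x^s$. Taking roots identifies reduced germs not
tangent to $x=0$ with finite $\sigma$-stable subsets of $B_0$, and branches
with orbits. The intersection number of two branches is the sum of
$\ord(\eta-\eta')$ over a root $\eta$ of one and a root $\eta'$ of the other.
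For a branch with $n$ roots,
\begin{equation}\label{eq:milnor}
\sum_{\eta\ne\eta'}\ord(\eta-\eta')=\mu-1+n .
\end{equation}
An equivariant bijection of roots which preserves the orders of differences
preserves the Puiseux characteristics too.

A \emph{ball} of level $s$, for rational $s\ge1$, is a set
$B=\{\xi\in B_0:\ord(\xi-\eta)\ge s\}$. The coefficient of $x^s$ divides $B$
into subsets indexed by $\CC$, which we call its \emph{directions}. A finite
set \emph{separates} in $B$ if it meets at least two directions. For a ball
or direction $U$, let $\sigma_U$ be the least positive power of $\sigma$
preserving $U$. Then $\sigma_B$ acts on the directions of $B$ as
multiplication by a root of unity.

\begin{definition}
The \emph{nodes} of $C$ are $B_0$ and the balls in which the roots of $C$
separate. A direction of a node is \emph{occupied} if it contains a root of
$C$. A germ $D$ not tangent to $x=0$ is \emph{adapted} if the roots of
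$C\cup D$ separate only in nodes of $C$.
\end{definition}

The nodes form a finite tree whose leaves are the roots of $C$. This tree,
with its levels and its action of $\sigma$, is determined by the Puiseux
characteristics and intersection numbers of the $C_i$. In particular it does
not depend on our coordinates.

Fix a type $T$ of multiplicity $n$, and an integer $h>1$ larger than the
orders of all differences of roots of $C\cup D$ for $D$ of type $T$. Let $T_h$
be the set of germs of type $T$ whose roots lie in $B_0$ and have no terms of
order $\ge h$. The exponents of these roots lie in $\frac1{n!}\ZZ$, so $T_h$
is a constructible set of finite dimension.

\begin{lemma}\label{lem:truncate}
Consider the subset of $\PP(\oO/\m^k)$, for large $k$, defining germs of type
$T$ not tangent to $x=0$. Truncation of roots maps it onto $T_h$, and the
fibres are affine spaces.
\end{lemma}

\begin{proof}
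Let $\{\eta_1,\ldots,\eta_n\}\in T_h$. We claim that the roots of $g\in\oO$
have these truncations if and only if $g(0,y)$ has order exactly $n$ and
\begin{equation}\label{eq:linear}
\ord g(x,\eta_j)\ \ge\ h+\sum_{l\ne j}\ord(\eta_j-\eta_l)
\qquad\text{for all } j .
\end{equation}
We may replace $g$ by its Weierstrass polynomial. Necessity is then clear.
Conversely, Lagrange interpolation and (\ref{eq:linear}) give
\[
g=\prod_l(y-\eta_l)\cdot\Big(1+\sum_l\frac{c_l}{y-\eta_l}\Big),
\qquad \ord c_l\ge h .
\]
The map $u\mapsto-c_j-u\sum_{l\ne j}c_l/(\eta_j-\eta_l+u)$ is a contraction
of $x^h\CC[[x^{1/n!}]]$, and its fixed point gives a root $\eta_j+u$ of $g$.
This proves the claim.

By the choice of $h$, every germ with these truncations has type $T$. The
conditions in the claim involve a finite jet of $g$. They are linear, apart
from the nonvanishing of the coefficient of $y^n$, so they cut out an affine
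space in $\PP(\oO/\m^k)$.
\end{proof}

\begin{lemma}\label{lem:vanish}
The germs in $T_h$ which have a prescribed set of tangent lines and are not
adapted form a set of Euler characteristic zero.
\end{lemma}

\begin{proof}
Stratify by the least level $s$ of a ball, not a node, in which the roots of
$C\cup D$ separate. There are finitely many strata, and $1<s<h$ on each.

If $B$ is a ball of level $s$ which is not a node, then the roots of $C$ in
$B$ share their coefficient of $x^s$. Call it $a_B$, and put $a_B=0$ if there
are no such roots. Let $z\in\CC^*$ act on $B$ by changing the coefficient $a$
of $x^s$ to $a_B+z(a-a_B)$, and let it act trivially on the nodes of level
$s$. This action on $B_0$ commutes with $\sigma$, fixes the roots of $C$, and
preserves the orders of differences and the coefficient of $x$. It therefore
acts on the stratum. Every $D$ in the stratum has a root in some non-node $B$
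of level $s$ with $a\ne a_B$. The orbit of that root is infinite, so $D$ is
not fixed.
\end{proof}

A germ $D$ is adapted exactly when each of its roots $\xi$ lies in an
unoccupied direction of some node $B(\xi)$, and no two lie in the same one.
Indeed, take $B(\xi)$ to be the smallest node containing $\xi$. Another root
of $C\cup D$ in the same direction would separate from $\xi$ in a smaller
ball, which is not a node. The converse is clear.

To record the answer, call the nodes and the roots of $C$ its \emph{sites}.
For sites $a,b$, let $s(a,b)$ be the level of the smallest node containing
both, and let $s(a)=s(a,a)$. A \emph{state} is a $\sigma$-invariant function
$\gamma$ from sites to weights. Put
\[
E_0(\gamma)=\sum_{a,b}s(a,b)(\gamma_a,\gamma_b)
-2\sum_a(s(a)+1)(\rho,\gamma_a),\qquad
m_i(\gamma)=\sum_{B,\eta}s(B,\eta)\,\gamma_B ,
\]
where the last sum is over nodes $B$ and roots $\eta$ of $C_i$. Let $\psi_p$
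be the substitution $e^\nu\mapsto e^{p\nu}$, $q\mapsto q^p$. For a node $B$,
define
\begin{equation}\label{eq:RB}
R_B=\frac{\Pi}{\prod_O\psi_{|O|}(\Pi)}\quad(B\ne B_0),\qquad\quad
R_{B_0}=\frac{\Pi^2}{\prod_O\psi_{|O|}(\Pi)} ,
\end{equation}
where $O$ runs over the $\sigma_B$-orbits of occupied directions of $B$. We
expand these as series in the $e^{-\alpha}$, $\alpha>0$.

\begin{proposition}\label{prop:sum}
We have
\[
F_C=\sum_\gamma n(\gamma)\,q^{E_0(\gamma)}\,
t_1^{m_1(\gamma)}\cdots t_r^{m_r(\gamma)} .
\]
The sum is over states vanishing on the roots, and $n(\gamma)$ is the product,
over one node $B$ from each $\sigma$-orbit, of the coefficient of
$e^{-\gamma_B}$ in $R_B$. The sum converges as a formal Laurent series after
any substitution $t_i=q^{2\nu_i}$ with weights $\nu_i$.
\end{proposition}

\begin{proof}
Let $\bD$ be a labelled adapted germ. Write $\beta_\xi$ for the label of the
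branch with root $\xi$, and put $\gamma_B=\sum_{B(\xi)=B}\beta_\xi$. For
distinct roots $\xi,\xi'$ of $D$ and a root $\eta$ of $C$,
\[
\ord(\xi-\xi')=s(B(\xi),B(\xi')),\qquad \ord(\xi-\eta)=s(B(\xi),\eta).
\]
Hence $\bD\cdot C_i=m_i(\gamma)$. Each label satisfies
$(\beta,\beta)=2(\rho,\beta)$, so (\ref{eq:milnor}) gives
\[
Q(\bD)=\sum_{\xi\ne\xi'}(\beta_\xi,\beta_{\xi'})\ord(\xi-\xi')
-2\sum_\xi(\rho,\beta_\xi)=E_0(\gamma).
\]

We integrate first over the germs whose tangent lines, other than those of
$C$, form a given finite set $S$. Choose the coordinates so that also
$\{x=0\}\notin S$. By Lemmas \ref{lem:truncate} and \ref{lem:vanish} we may
work with truncated roots, and keep only adapted germs. Such a germ is given
by a finite $\sigma$-stable set of unoccupied directions, together with an
equivariant choice of a series in each. The choices of truncated series form
an affine space, so only the directions matter.

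Let $B\ne B_0$ be a node, and let $p$ be the order of the action of
$\sigma_B$ on its directions. The orbits of nonzero directions are
parameterized by a copy of $\CC^*$. If $k$ of them are occupied, the rest form
a curve of Euler characteristic $-k$. A branch with label $\beta$ placed there
adds $p\beta$ to $\gamma_B$. The signed sum of $e^{-\beta}$ over all labels is
$\Pi-1$, so these branches have generating function $\psi_p(\Pi)^{-k}$. The
zero direction gives a further factor $\Pi$ if it is unoccupied. The product
is $R_B$.

The node $B_0$ gives the factor $(\Pi-1)^{|S|}$. Nothing else depends on $S$,
and in each multiplicity the adapted germs belong to a finite list of types
which is independent of $S$. We may therefore integrate over $S$ term by term.
If $C$ has $k$ tangent lines, $S$ ranges over the finite subsets of $\PP^1$
minus $k$ points, and the result is $\Pi^{2-k}=R_{B_0}$.

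Finally, the matrix $s(a,b)-1$ is a nonnegative combination of the matrices
indicating that $a$ and $b$ both lie in a given node. It is therefore positive
semidefinite, and the quadratic part of $E_0$ is at least
$(|\gamma|,|\gamma|)$, where $|\gamma|=\sum_a\gamma_a$. When $n(\gamma)\ne0$
every $\gamma_B$ is a sum of positive roots. On such states this bound grows
quadratically, while all other terms in the exponent of $q$ are linear.
\end{proof}

\section{The braid of Puiseux roots}\label{sec:braid}

As $x$ runs once around a small circle, the roots of $C$ trace a braid whose
closure is $L$. The writhe of its $i$-th component is
$\omega_i=\sum_{\eta\ne\eta'}\ord(\eta-\eta')$, summed over roots of $C_i$.
For a root $\eta$ of $C_i$ put $V_\eta=V_{\lambda_i}$, and let
$V=\bigotimes_\eta V_\eta$. The monodromy $\sigma$ acts on $V$ by permuting
the factors. Let $\Omega\in\g\otimes\g$ be dual to the invariant form, and let
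$\Omega_{\eta\eta'}$ be its action on the indicated factors.

We use the theorem of Drinfeld and Kohno \cite{D,K} in the following form; see
\cite[\S1.4]{BK}. Put $q=e^\hbar$. The $R$-matrix action of color-preserving
braids on the multiplicity space of $V_\lambda$ in the quantized tensor
product is conjugate to the monodromy, on $\Hom_\g(V_\lambda,V)[[\hbar]]$, of
\begin{equation}\label{eq:KZ}
d\Psi=\frac{\hbar}{2\pi i}\sum_{\eta\ne\eta'}
\Omega_{\eta\eta'}\,d\log(z_\eta-z_{\eta'})\,\Psi .
\end{equation}

\begin{lemma}\label{lem:trace}
Let $H=\sum_{\eta\ne\eta'}\ord(\eta-\eta')\,\Omega_{\eta\eta'}$. Then
\[
q^{\sum\omega_ic(\lambda_i)}J_{\lambda_1,\ldots,\lambda_r}(L)
=\sum_\lambda\ev(\ch V_\lambda)\,
\tr\big(\sigma q^H\,\big|\,\Hom_\g(V_\lambda,V)\big).
\]
\end{lemma}

\begin{proof}
The left side is the invariant in the blackboard framing, that is, the quantum
trace of the braid. It equals the right side with the monodromy of
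(\ref{eq:KZ}) in place of $\sigma q^H$. Along the path
$z_\eta=\eta(\varepsilon e^{2\pi i\theta})$, $0\le\theta\le1$, the equation
reads
\[
d\Psi/d\theta=\hbar\,(H+o(1))\,\Psi ,
\]
uniformly in $\theta$ as $\varepsilon\to0$. The monodromy is parallel transport
followed by the permutation of the factors, so it tends to $\sigma q^H$ in
each order of $\hbar$. Its trace is independent of $\varepsilon$.
\end{proof}

\section{Cancellation of Weyl denominators}\label{sec:proof}

We now treat roots and nodes alike. For a root $\eta$ of $C_i$, set
\[
R_\eta=\Pi\cdot\ch V_{\lambda_i},\qquad c_\eta=c(\lambda_i),
\]
and set $c_B=0$ for a node. From now on $n(\gamma)$ denotes the product, over
one site $a$ from each $\sigma$-orbit, of the coefficient of $e^{-\gamma_a}$
in $R_a$. By (\ref{eq:weyl}), the factor belonging to $C_i$ is $\epsilon(w_i)$
if $\gamma$ takes the value $\nu_i=\rho-w_i(\lambda_i+\rho)$ on its roots, and
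is zero for other values. Put
\[
E(\gamma)=E_0(\gamma)-\sum_as(a)c_a .
\]
Suppose $\gamma$ takes the values $\nu_i$ on the roots, and let $\gamma'$ be
its part supported on the nodes. Using (\ref{eq:milnor}) and
$(\nu_i,\nu_i)=2(\rho,\nu_i)+c(\lambda_i)$, we find
\begin{equation}\label{eq:split}
E(\gamma)=\sum_i\omega_ic(\lambda_i)+Q\Big(\sum_i\nu_iC_i\Big)
+E_0(\gamma')+2\sum_i(\nu_i,m_i(\gamma')).
\end{equation}
By Proposition \ref{prop:sum} and Lemma \ref{lem:trace}, Theorem
\ref{thm:main} is therefore equivalent to
\begin{equation}\label{eq:goal}
\sum_\gamma n(\gamma)\,q^{E(\gamma)}=|W|\sum_\lambda\ev(\Pi\ch V_\lambda)\,
\tr\big(\sigma q^H\,\big|\,\Hom_\g(V_\lambda,V)\big).
\end{equation}

We localize both sides. Let $U$ be a node or an occupied direction of a node,
and let $s$ be the level of that node. For a $\sigma_U$-invariant function
$\gamma$ on the sites contained in $U$, define $n(\gamma)$ as before, using
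$\sigma_U$-orbits, and put
\[
E_U(\gamma)=\sum_{a,b}(s(a,b)-s)(\gamma_a,\gamma_b)
-\sum_a(s(a)-s)\big(2(\rho,\gamma_a)+c_a\big),
\]
\[
Z_U=\sum_\gamma n(\gamma)\,q^{E_U(\gamma)}\,e^{-|\gamma|}.
\]
Each $e^\nu$ has finitely many contributions. On the other side, let $V_U$ be
the tensor product of the $V_\eta$ with $\eta\in U$, and put
\[
H_U=\sum_{\eta\ne\eta'\in U}(\ord(\eta-\eta')-s)\,\Omega_{\eta\eta'},\qquad
\Phi_U=\sum_\lambda\ch V_\lambda\cdot
\tr\big(\sigma_Uq^{H_U}\,\big|\,\Hom_\g(V_\lambda,V_U)\big).
\]
Write $c_U=\sum_{\eta\in U}c_\eta$. The operator
$\sum_{\eta\ne\eta'\in U}\Omega_{\eta\eta'}$ is the Casimir operator of $V_U$
minus $c_U$, so it acts on the $V_\lambda$-isotypic part by $c(\lambda)-c_U$.
These operators commute for nested or disjoint sets. Hence $H_U$ is
diagonalizable with rational eigenvalues, and $\Phi_U$ is a finite sum of
monomials in the $e^\nu$ and rational powers of $q$.

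\begin{lemma}\label{lem:induction}
We have $Z_U=\Pi\,\Phi_U$ for $U\ne B_0$, and $Z_{B_0}=\Pi^2\,\Phi_{B_0}$.
\end{lemma}

\begin{proof}
We work from the leaves of the tree towards $B_0$. There are three cases.

Suppose $U$ is a direction containing a single root $\eta$. Then $E_U$ and
$H_U$ vanish, $Z_U=R_\eta$, and $\Phi_U=\ch V_\eta$.

Suppose $U$ is a direction containing several roots. The smallest ball
containing them is a node $B$, of level $s+d$ say. It contains the same sites
as $U$, and $\sigma_B=\sigma_U$. From the definitions,
\[
E_U(\gamma)-E_B(\gamma)=d\,\big(c(-|\gamma|)-c_U\big).
\]
Thus $Z_U$ is obtained from $Z_B$ by multiplying each $e^\nu$ by
$q^{d(c(\nu)-c_U)}$. Likewise $\Phi_U$ is obtained from $\Phi_B$ by
multiplying each $\ch V_\lambda$ by $q^{d(c(\lambda)-c_U)}$. By
(\ref{eq:weyl}), every $e^\nu$ occurring in $\Pi\ch V_\lambda$ has
$c(\nu)=c(\lambda)$. So the statement passes from $B$ to $U$.

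Suppose finally that $U=B$ is a node. Then $E_B$ is the sum of the $E_{U'}$
over the occupied directions $U'$ of $B$, and the same holds for $H_B$. Choose
a direction $U_O$ in each $\sigma_B$-orbit $O$ of these. An invariant function
on the sites lying in the directions of $O$ consists of $|O|$ copies of a
$\sigma_{U_O}$-invariant function on the sites in $U_O$. Hence
\[
Z_B=R_B\prod_O\psi_{|O|}(Z_{U_O}).
\]
To compute $\Phi_B$, evaluate characters at an element $g$ of the maximal
torus, and let $A$ be the operator $q^{H_{U_O}}g$ on $V_{U_O}$. It commutes
with $\sigma_{U_O}=\sigma_B^{|O|}$. On $\bigotimes_{U'\in O}V_{U'}$, the
operator $\sigma_Bq^{H_B}g$ applies a copy of $A$ to every factor and permutes
the factors cyclically. Its trace is that of $\sigma_{U_O}A^{|O|}$ on
$V_{U_O}$. Hence
\[
\Phi_B=\prod_O\psi_{|O|}(\Phi_{U_O}).
\]
Substitute $Z_{U_O}=\Pi\,\Phi_{U_O}$. The factors $\psi_{|O|}(\Pi)$ cancel the
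denominator of (\ref{eq:RB}).
\end{proof}

Since $B_0$ has level $1$,
\begin{equation}\label{eq:last}
E(\gamma)-E_{B_0}(\gamma)=c(-|\gamma|)-2(\rho,|\gamma|)-c_{B_0}.
\end{equation}
Define $G(e^\nu)=q^{c(\nu)+2(\rho,\nu)}$. Grouping states by $|\gamma|$, we see
that the left side of (\ref{eq:goal}) is
$q^{-c_{B_0}}G(\Pi^2\Phi_{B_0})$. Now
$c(\nu)+2(\rho,\nu)=\|\nu+2\rho\|^2-4\|\rho\|^2$, so with
$\Lambda=\lambda+\rho$,
\begin{align*}
G(\Pi^2\ch V_\lambda)
&=\sum_{w,w'}\epsilon(ww')\,q^{\|w\Lambda+w'\rho\|^2-4\|\rho\|^2}\\
&=|W|\,q^{c(\lambda)}\sum_w\epsilon(w)\,q^{2(\rho,w\Lambda-\rho)}
\ =\ |W|\,q^{c(\lambda)}\ev(\Pi\ch V_\lambda).
\end{align*}
On $\Hom_\g(V_\lambda,V)$ we have $H=H_{B_0}+c(\lambda)-c_{B_0}$. This gives
(\ref{eq:goal}), and with it Theorem \ref{thm:main}. \hfill$\blacksquare$

\section{The large color expansion}\label{sec:resum}

Let $C$ be unibranch. Then $\sigma$ is transitive on its roots, so the
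occupied directions of each node form a single orbit. Thus $R_{B_0}=\Pi$, and
every other node has $R_B=\Pi/\psi_p(\Pi)$, where $p$ is its number of
occupied directions. Read $e^\nu$ as the function $e^{(\nu,h)}$ of a point $h$
of the complexified weight space. Then every $R_B$ is holomorphic near $h=0$.

Take one variable $h_v$ for each $\sigma$-orbit $v$ of sites, and write $*$
for the orbit of roots. For a polynomial function $P$ of the state, let
$P(-\partial)$ be the differential operator with constant coefficients which
multiplies $\exp(-\sum_v(\gamma_v,h_v))$ by $P(\gamma)$. Write
$m_1(\gamma)=\sum_{v\ne*}m_v\gamma_v$; the numbers $m_v$ are positive. By
Proposition \ref{prop:sum}, $F_k$ is obtained from
\[
\frac{1}{k!}\,E_0(-\partial)^k\prod_{v\ne*}R_v(h_v)
\]
by the substitution $e^{-(\beta,h_v)}=t^{m_v\beta}$. So it is rational and
regular at $t=1$.

For $w\in W$, put $\nu_w=\rho-w(\lambda+\rho)$ and
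\[
f_w=\epsilon(w)\,e^{-(\nu_w,h_*)}\prod_{v\ne*}R_v(h_v),\qquad
I_w=\big(e^{\hbar E(-\partial)}f_w\big)(0)\ \in\ \CC[[\hbar]].
\]
We evaluate $I_w$ by (\ref{eq:split}). The last term there exponentiates to the
translation of each $h_v$ by $-2\hbar m_v\nu_w$. Therefore
\begin{equation}\label{eq:Iw}
I_w=\epsilon(w)\,q^{\omega_1c(\lambda)+2(\rho,\nu_w)(\mu(C)-1)}
\sum_kF_k(q^{2\nu_w})\,\hbar^k .
\end{equation}

\begin{lemma}\label{lem:sumI}
$\sum_wI_w=|W|\,\ev(\Pi)\,q^{\omega_1c(\lambda)}J_\lambda(L)$.
\end{lemma}

\begin{proof}
Apply $e^{\hbar E_{B_0}(-\partial)}$ to $\sum_wf_w=\prod_vR_v(h_v)$, and
restrict to $h_v=|v|\,h$, where $|v|$ is the size of the orbit. In each order
of $\hbar$ we get a rational function of the $e^{(\nu,h)}$. Its expansion in
the $e^{-\alpha}$ is the corresponding coefficient of $Z_{B_0}$. By Lemma
\ref{lem:induction} the restriction is therefore $\Pi^2\Phi_{B_0}$, as an
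identity of rational functions, and hence also near $h=0$.

By (\ref{eq:last}), $E-E_{B_0}$ is a polynomial in
$|\gamma|=\sum|v|\gamma_v$. The corresponding operator differentiates only
along the subspace $h_v=|v|h$. Applying its exponential and putting $h=0$ gives
$q^{-c_{B_0}}G(\Pi^2\Phi_{B_0})$, which was computed at the end of Section
\ref{sec:proof}.
\end{proof}

\begin{lemma}\label{lem:sym}
$I_w$ is independent of $w$.
\end{lemma}

\begin{proof}
Put $d_a=1$ if $a$ is a root or $B_0$, and $d_B=1-p$ for any other node with
$p$ occupied directions. Counting leaves in the tree shows that the $d_b$ sum
to $1$ over the sites in any node other than $B_0$, and to $2$ over all sites.
Summing by parts along the chain of nodes containing $a$, we get
\[
\sum_bs(a,b)\,d_b=2+(s(a)-1)=s(a)+1 .
\]
It follows that in the variables $\ell_a=\gamma_a-d_a\rho$ the linear term of
$E$ disappears:
\[
E=\sum_{a,b}s(a,b)(\ell_a,\ell_b)+\text{constant}.
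\]
Write $f_w=\exp(-\sum_vd_v(\rho,h_v))\,\hat f_w$. Then $I_w$ is obtained from
$\hat f_w$ by applying an operator invariant under the diagonal action of $W$,
and evaluating at $0$. With $A=e^\rho\Pi$, which is alternating,
\[
\hat f_w=\epsilon(w)\,e^{(w(\lambda+\rho),h_*)}\,A(h_{B_0})
\prod_{v\ne *,B_0}\frac{A(h_v)}{A(p_vh_v)} .
\]
Thus $\hat f_w(h)=\hat f_1(w^{-1}h)$, and $I_w=I_1$.
\end{proof}

Lemmas \ref{lem:sumI} and \ref{lem:sym} give
$I_1=\ev(\Pi)\,q^{\omega_1c(\lambda)}J_\lambda(L)$. As $\nu_w=-\lambda$ for
$w=1$, comparison with (\ref{eq:Iw}) proves Theorem \ref{thm:resum}.
\hfill$\blacksquare$

\end{document}
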